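\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Th}[1]{\|#1\|_{\mathrm{Th}}}

\title{Conformal moduli of links with many components}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Conformal modulus, capacity, solid torus, link complement, Brunnian link, Thurston norm, divergence-free field, magnetic energy, maximal function}

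\begin{document}

\begin{abstract}
Freedman and He proved that a nontrivial link of $k$ solid tori in $\R^3$ has a component of conformal modulus $O(\sqrt k)$. We prove the conjecture that this bound can be replaced by a constant independent of $k$. More generally, we show that the $L^{3/2}$-energy of a link of unit flux tubes grows at least linearly with the number of essential, pairwise nonparallel components. The linear rate is sharp.

The proof deforms curves in the tori into a graph whose size is controlled by the energy alone. A linear relation in the homology of this graph then produces a surface that is too simple for the Thurston norm of the link.
\end{abstract}

\maketitle

\section{Introduction}

An unknotted solid torus in $\R^3$ can be made as short and thick as we like by shrinking its hole. Knotting the torus prevents this. So does threading it through a second torus, provided that the second torus has to stay thick as well. The situation is less clear for a link of many tori. In a Brunnian link, for instance, every proper sublink is trivial, so an obstruction has to involve all components at once.

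Thickness will be measured by a conformal capacity. The \emph{modulus} of a solid torus $T\subset\R^3$ is
\[
m(T)=\inf_\varphi\int_T|\nabla\varphi|^3\,dx,
\]
where $\varphi$ ranges over the smooth maps $T\to\R/\Z$ that have degree one on the core of $T$. Short, thick tori have large modulus. Our solid tori are smooth and compact, although this is not a real restriction (Remark \ref{r:open}). A \emph{link of solid tori} is a family $\T=(T_1,\dots,T_k)$ of pairwise disjoint solid tori. It is \emph{trivial} if the cores bound pairwise disjoint embedded discs.

We show that a link of sufficiently thick tori is trivial, with a threshold that does not depend on $k$. We first recall what is known.

\subsection{The estimates of Freedman and He}
The modulus is dual to an energy. Let $X$ be a divergence-free vector field on $T$, tangent to $\partial T$, with flux $\Phi$ through a meridian disc. Then $\Phi=\int_T X\cdot\nabla\varphi\,dx$ for every $\varphi$ as above, and H\"older's inequality gives
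\begin{equation}\label{eq:holder}
\int_T|X|^{3/2}\,dx\ge|\Phi|^{3/2}\,m(T)^{-1/2}.
\end{equation}
This is sharp (Lemma \ref{l:flux}). The infimal $L^{3/2}$-energy of a field with unit flux in every component of $\T$ is therefore
\[
\E(\T)=\sum_{i=1}^k m(T_i)^{-1/2}.
\]
Topological lower bounds for such energies limit the relaxation of a magnetic field frozen into a fluid; see \cite{Mo} and \cite[Chapter III]{AK}.

In \cite{FH1}, Freedman and He bounded the smaller of the moduli of two tori with nonzero linking number. In \cite{FH2} they treated all knots and links, using the asymptotic crossing number and a theorem of Gabai \cite{Ga} on the Thurston norm. If no component is a split unknot, their estimates give $\E(\T)\ge ck^{3/4}$. It follows that every nontrivial link satisfies
\begin{equation}\label{eq:FH}
\min_i m(T_i)\le C\sqrt k .
\end{equation}
Their work left open the conjecture that the right-hand side of \eqref{eq:FH} can be replaced by a universal constant; see the account of Arnold and Khesin \cite[Chapter III, \S5]{AK}.

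Related extremal problems have been studied since then. Agol, Marques and Neves \cite{AMN} found the least M\"obius cross energy of a nonsplit two-component link, and Guerra and Prywes \cite{GP} studied the conformal capacity of two linked curves. Cantarella, Kusner and Sullivan \cite{CKS2} obtained sharp length bounds for certain links of round tubes of unit radius. To our knowledge, the dependence on $k$ in \eqref{eq:FH} has not been improved.

\subsection{Bounds that are uniform in the number of components}
Our first result settles the conjecture.

\begin{thm}\label{t:uniform}
There is an absolute constant $C$ such that every nontrivial link of solid tori $(T_1,\dots,T_k)$ in $\R^3$ satisfies
\[
\min\{m(T_1),\dots,m(T_k)\}\le C.
\]
\end{thm}

This is a consequence of a linear lower bound for $\E$. Let $Y=\Sp^3\setminus\bigcup_i\inte T_i$ be the exterior of $\T$. A \emph{longitude} of $T_i$ is a simple closed curve on $\partial T_i$ that is homotopic in $T_i$ to the core and null-homologous in $\Sp^3\setminus\inte T_i$. We call $T_i$ \emph{inessential} if a longitude bounds a properly embedded disc in $Y$, that is, if the core is a split unknot. Otherwise $T_i$ is \emph{essential}. Two distinct components are \emph{parallel} if their longitudes cobound a properly embedded annulus in $Y$. We write $\nu(\T)$ for the largest number of essential, pairwise nonparallel components of $\T$.

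\begin{thm}\label{t:main}
There is an absolute constant $c>0$ such that every link of solid tori $\T$ in $\R^3$ satisfies
\[
\sum_{i=1}^k m(T_i)^{-1/2}\ge c\,\nu(\T).
\]
\end{thm}

We have $\nu(\T)=k$ for hyperbolic links, for Brunnian links, and for chains with $k\ge4$. In these cases the exponent $3/4$ of Freedman and He improves to $1$, which is optimal by Example \ref{ex:chain}. From \eqref{eq:holder} and H\"older's inequality we obtain the following statement about fields.

\begin{cor}\label{c:energy}
Let $X$ be a divergence-free field on $\bigcup_iT_i$, tangent to the boundary, whose flux in each $T_i$ is at least $\Phi$ in absolute value. Let $V$ be the total volume of the tori. Then, with an absolute constant $c>0$,
\[
\int|X|^{3/2}\,dx\ge c\,\Phi^{3/2}\nu(\T)
\qquad\text{and}\qquad
\int|X|^{2}\,dx\ge c\,\Phi^{2}\nu(\T)^{4/3}V^{-1/3}.
\]
\end{cor}

For example, a Brunnian link of $k$ tubes of unit flux and unit volume has magnetic energy at least $ck$.

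The method also gives information on the Thurston norm $\Th{\cdot}$ on $H_2(Y,\partial Y;\R)=\R^k$; see Section \ref{ss:thurston} for the definition.

\begin{thm}\label{t:widths}
There is an absolute constant $C$ with the following property. Suppose that all components of $\T$ are essential, and let $n$ be an integer with $1\le n\le\E(\T)$. Then $\R^k$ has a subspace of codimension less than $n$ on which
\[
\Th{a}\le C\,n^{-1/3}\,\E(\T)^{4/3}\max_i|a_i|.
\]
\end{thm}

The case $n=1$ is, up to the constant, the type of estimate found in \cite{FH2}. The decay in $n$ is sharp by Example \ref{ex:torusknots}.

Before describing the proof of Theorem \ref{t:main}, we deduce Theorem \ref{t:uniform} from it.

\begin{proof}[Proof of Theorem \ref{t:uniform}]
After passing to a minimal nontrivial sublink, we may assume that every proper sublink is trivial. If $T_j$ were inessential, then $\T$ would be the split union of an unknot and a trivial link, and hence trivial.

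Suppose that $T_j$ is parallel to $T_i$. Then the link of cores is obtained, up to isotopy, from a trivial link by adding a longitude of one component. A parallel copy of the disc spanning that component shows that $\T$ is again trivial.

Thus $\nu(\T)=k$. By Theorem \ref{t:main}, some $i$ satisfies $m(T_i)^{-1/2}\ge c$.
\end{proof}

\subsection{Outline of the proof of Theorem \ref{t:main}}
Write $\E=\E(\T)$. The steps below are numbered by the subsections in which they are carried out.
\begin{enumerate}
\item[\ref{ss:graph}.] We take a field with unit flux in each torus and nearly least energy. The dyadic cubes near which this field is strong determine a graph $G$. By the maximal theorem, $G$ has $O(\E)$ edges, whatever the value of $k$.
\item[\ref{ss:deform}.] We deform closed curves into $G$. The number of edges used and the flux crossed on the way are both bounded by the length of the curve in a suitable conformal metric.
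\item[\ref{ss:upper}.] In each torus we choose a closed curve that is short relative to its degree. A linear relation among these curves in $H_1(G)$ gives a singular surface spanning them. This bounds the Thurston norm from above on a subspace of codimension $O(\E)$.
\item[\ref{ss:lower}.] We bound the Thurston norm from below on classes that have longitudinal boundary and are supported on essential, pairwise nonparallel components.
\item[\ref{ss:end}.] If $\nu(\T)$ is much larger than $\E$, a dimension count produces a nonzero class for which the two bounds are incompatible.
\end{enumerate}

The duality between modulus and energy, the estimate for linking numbers, and the use of Gabai's theorem to compare flux with the Thurston norm are due to Freedman and He \cite{FH1,FH2}. We prove the versions we need in Section \ref{s:prelim}. The deformation step combines the averaging over cone points of Federer and Fleming \cite{FF} with a randomly shifted dyadic grid, as used by Arora \cite{Ar}. The count of cubes resembles the counting of bound states in \cite{Fe}. For a single curve, Gromov and Guth \cite{GG} constructed a decomposition of space whose size is bounded by the conformal length of the curve.

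The main new point is the use of linear relations between different components. We cannot replace the tori by their cores, since the modulus only provides short curves of uncontrolled degree (Example \ref{ex:degree}). We also do not span these curves one at a time. Instead we span a combination of them that cancels in the graph, so that only local fillings are needed.

\subsection*{Structure of the paper}
Section \ref{s:examples} contains examples, including those that show sharpness. In Section \ref{s:prelim} we collect the required facts on the modulus and the Thurston norm. Theorems \ref{t:main} and \ref{t:widths} are proved in Section \ref{s:main}. Two elementary integral estimates are proved in Appendix \ref{appendix}. Throughout, $c$ and $C$ denote positive absolute constants that may change from line to line.

\section{Examples of links of solid tori}\label{s:examples}

\subsection{Tori of large modulus}
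We orient the core of each solid torus $T$. This identifies $H_1(T;\Z)$ with $\Z$, and the class of a closed curve in $T$ is called its \emph{degree}.

\begin{example}\label{ex:degree}
Let $V$ be a round solid torus and let $d\ge1$. Since the $(d,1)$ torus knot is trivial, there is an unknotted solid torus $T\supset V$ in which the core of $V$ has degree $d$. If $\varphi$ has degree one on $T$, then $d^{-1}\nabla\varphi$ is the gradient of a map of degree one on $V$. Hence
\[
m(T)\ge d^3\,m(V),
\]
regardless of the shape of $T\setminus V$. A large modulus may thus be caused by curves of large degree.

Placing copies of $T$ in disjoint balls, we see that trivial links can have all moduli arbitrarily large. By Theorem \ref{t:uniform}, no other link type has this property.
\end{example}

\subsection{Sharpness}

\begin{example}[Chains]\label{ex:chain}
Arrange $k\ge4$ congruent round solid tori in an open chain. Each has nonzero linking number with a neighbor and so is essential. Parallel components have the same linking numbers with the remaining components, up to sign, and are not linked with each other. Hence no two components of the chain are parallel. Thus $\nu(\T)=k$, while $\E(\T)=k\,m(T_1)^{-1/2}$. The order of growth in Theorem \ref{t:main} cannot be improved.
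\end{example}

\begin{example}[Torus knots]\label{ex:torusknots}
Let $T$ be an embedded normal tube of radius one about a curve of length $L$. The unit field orthogonal to the normal discs is divergence-free and has flux $\pi$, and $T$ has volume $\pi L$. By \eqref{eq:holder}, $m(T)^{-1/2}\le L/\sqrt\pi$. The $(q,q+1)$ torus knot has such a tube with $L\le Cq^{3/2}$; see \cite{CKS1}.

Let $q$ be large and let $\T$ be the split union of $2n$ copies of this tube. Then
\[
\E(\T)\le Cnq^{3/2}\qquad\text{and}\qquad\Th{a}=(q^2-q-1)\sum_i|a_i|.
\]
Intersect a subspace of codimension less than $n$ with the cube $[-1,1]^{2n}$. An extreme point $a$ of the intersection has at least $n$ coordinates equal to $\pm1$. Hence $\Th a\ge cnq^2\ge c\,n^{-1/3}\E(\T)^{4/3}$, which matches Theorem \ref{t:widths}.
\end{example}

Theorem \ref{t:main} counts a family of parallel components only once. We do not know whether this is necessary.

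\begin{question}
Is $\E(\T)\ge ck$ whenever all $k$ components are essential? A test case is a single ring carrying $k-1$ parallel rings.
\end{question}

\section{Modulus and Thurston norm: preliminaries}\label{s:prelim}

\subsection{Flux forms and short curves}\label{ss:duality}
Let $T$ be a solid torus, and fix a smooth map $\varphi_0:T\to\R/\Z$ of degree one. Smooth functions are dense in $W^{1,3}(T)$, so
\begin{equation}\label{eq:sobolev}
m(T)=\inf\Big\{\int_T|d\varphi_0+du|^3\,dx:\ u\in W^{1,3}(T)\Big\}.
\end{equation}
Let $Z$ be the space of smooth closed $2$-forms with compact support in $\inte T$. These correspond to divergence-free fields, and $|\omega|$ denotes the length of the corresponding field. The \emph{flux} of $\omega\in Z$ is $\Phi(\omega)=\int_Td\varphi_0\wedge\omega$. It equals the integral of $\omega$ over a suitably oriented meridian disc. Since $\Phi$ does not vanish identically on $Z$, H\"older's inequality shows that $m(T)>0$.

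\begin{lemma}\label{l:flux}
There is $\omega\in Z$ with $\Phi(\omega)=1$ and $\int|\omega|^{3/2}\,dx\le2\,m(T)^{-1/2}$.
\end{lemma}

\begin{proof}
Let $N$ be the norm of $\Phi$ on $(Z,\|\cdot\|_{3/2})$. By the Hahn--Banach theorem there is a $1$-form $\alpha\in L^3(T)$ with $\|\alpha\|_3=N$ and $\int\alpha\wedge\omega=\Phi(\omega)$ for all $\omega\in Z$. Then $\alpha-d\varphi_0$ annihilates $Z$, so by de Rham's theorem it equals $du$ for a distribution $u$ on $\inte T$. As $T$ is smooth and $du\in L^3$, we have $u\in W^{1,3}(T)$. Now \eqref{eq:sobolev} gives $m(T)\le N^3$. The infimum of $\int|\omega|^{3/2}$ over forms of flux one is $N^{-3/2}\le m(T)^{-1/2}$.
\end{proof}

\begin{lemma}\label{l:curve}
Let $h$ be a positive continuous function on $T$. There is a closed polygon $\gamma$ in $\inte T$, not necessarily simple, of degree $d\ge1$, such that
\[
\frac1d\int_\gamma h\,ds\le2\,m(T)^{-1/3}\|h\|_{L^3(T)}.
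\]
\end{lemma}

\begin{proof}
Denote the right-hand side by $b$. If the claim fails, then $\int_\gamma h\,ds\ge b\int_\gamma d\varphi_0$ for every closed polygon $\gamma$ in $\inte T$. Fix $x_0\in\inte T$ and set
\[
u(x)=\inf_\beta\Big(\frac1b\int_\beta h\,ds-\int_\beta d\varphi_0\Big),
\]
where $\beta$ ranges over polygonal paths in $\inte T$ from $x_0$ to $x$. Closing $\beta$ by a fixed path from $x$ to $x_0$ shows that $u(x)$ is finite. For each segment $[x,y]\subset\inte T$ we have
\[
\Big|u(y)-u(x)+\int_{[x,y]}d\varphi_0\Big|\le\frac1b\int_{[x,y]}h\,ds.
\]
Hence $u\in W^{1,\infty}(T)$ and $|d\varphi_0+du|\le h/b$ almost everywhere. By \eqref{eq:sobolev}, $m(T)\le m(T)/8$, which is impossible.
\end{proof}

For a link of solid tori, let $\lk_{ij}$ be the linking number of the cores of $T_i$ and $T_j$ if $i\ne j$, and put $\lk_{ii}=0$.

\begin{lemma}\label{l:linking}
There is an absolute constant $m_0$ such that $\lk_{ij}=0$ whenever $m(T_i)\ge m_0$ and $m(T_j)\ge m_0$.
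\end{lemma}

\begin{proof}
Let $i\neq j$, and let $\omega_i$, $\omega_j$ be given by Lemma \ref{l:flux}. The Biot--Savart formula gives a $1$-form $\alpha$ on $\R^3$ with $d\alpha=\omega_j$ and
\[
|\alpha(x)|\le\frac1{4\pi}\int\frac{|\omega_j(y)|}{|x-y|^2}\,dy.
\]
On $T_i$ this form is closed, with period $\pm\lk_{ij}$ along the core. By the Hardy--Littlewood--Sobolev inequality,
\[
|\lk_{ij}|=\Big|\int\alpha\wedge\omega_i\Big|\le C\|\omega_i\|_{3/2}\|\omega_j\|_{3/2}\le C\big(m(T_i)\,m(T_j)\big)^{-1/3}.
\]
The left-hand side is an integer, and the claim follows.
\end{proof}

\subsection{The Thurston norm}\label{ss:thurston}
Let $Y$ be the exterior of $\T$. Excision and the boundary map give isomorphisms
\[
H_2(Y,\partial Y;\Z)\cong H_2\Big(\Sp^3,\bigcup_iT_i;\Z\Big)\cong H_1\Big(\bigcup_iT_i;\Z\Big)=\Z^k.
\]
Thus a surface represents $a=(a_1,\dots,a_k)$ precisely when its boundary has total degree $a_i$ in $T_i$ for each $i$.

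For a compact oriented surface $F$, let $\chi_-(F)$ be the sum of $\max\{0,-\chi(F')\}$ over the components $F'$ of $F$. For $a\in\Z^k$, the \emph{Thurston norm} $\Th a$ is the least value of $\chi_-$ among properly embedded oriented surfaces in $Y$ that represent $a$. It extends to a seminorm on $\R^k$ \cite{Th}. We use the following theorem, which holds in every compact oriented $3$-manifold.

\begin{thm}[Gabai {\cite[Corollary 6.18]{Ga}}]\label{t:gabai}
If $F$ is a compact oriented surface and a continuous map $(F,\partial F)\to(Y,\partial Y)$ represents $a$, then $\Th a\le\chi_-(F)$.
\end{thm}

\subsection{Surfaces that cross the tori}\label{ss:crossing}
Let $\sigma\ge0$ be a continuous function on $\R^3$. For a Lipschitz map $f:F\to\R^3$ of a compact surface, we define the weighted area
\[
A_\sigma(f)=\int_F(\sigma\circ f)\,J_f,
\]
where $J_f$ is the area element pulled back by $f$. The next lemma says that a surface may pass through the tori at a cost bounded by the flux it meets.

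\begin{lemma}\label{l:surface}
Suppose that all components of $\T$ are essential. For each $i$, let $\omega_i$ be a smooth closed $2$-form of flux one with compact support in $\inte T_i$. Put $\omega=\sum_i\omega_i$. Let $F$ be a compact oriented surface and $f:F\to\R^3$ a Lipschitz map with $f(\partial F)\subset\bigcup_i\inte T_i$. If $f|_{\partial F}$ has total degree $a_i$ in $T_i$ for each $i$, then
\[
\Th a\le\chi_-(F)+A_{|\omega|}(f).
\]
\end{lemma}

\begin{proof}
Each map $\pi_1(\partial T_i)\to\pi_1(Y)$ is injective. Otherwise the loop theorem would give a compressing disc in $Y$. Its boundary would be null-homologous outside $T_i$ and hence a longitude, contrary to the hypothesis.

We can approximate $f$ by smooth maps, uniformly and in $W^{1,2}$, and the weighted areas then converge. So we may assume that $f$ is smooth and transverse to $\partial Y$. Put $\Lambda=A_{|\omega|}(f)$.

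Consider triples $(g,F_0,F_1)$ in which $g:F\to\R^3$ is Lipschitz and $F_0$, $F_1$ are compact subsurfaces with union $F$ such that
\begin{enumerate}
\item[(i)] $F_0\cap F_1=\partial F_0$, and this is a finite union of circles in the interior of $F$;
\item[(ii)] $g(F_0)\subset Y$ and $g(F_1)\subset\bigcup_iT_i$;
\item[(iii)] $g|_{F_0}$ represents $a$, and $\int_{F_1}|g^*\omega|\le\Lambda$.
\end{enumerate}
One such triple is $(f,f^{-1}(Y),f^{-1}(\bigcup_iT_i))$. Choose a triple for which $\partial F_0$ has as few circles as possible.

Suppose that a component $D$ of $F_0$ or $F_1$ is a disc with $\partial D\subset\partial F_0$, and that $g|_{\partial D}$ is null-homotopic in $\partial Y$. Redefine $g$ on $D$ as a Lipschitz map into $\partial Y$, and transfer $D$ to the other subsurface. The circle that disappears has degree zero, and $\omega$ vanishes on $\partial Y$. So (i)--(iii) still hold, which contradicts minimality.

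By $\pi_1$-injectivity, it follows that no component of $F_0$ is a disc. Next let $D$ be a disc component of $F_1$ with $\partial D\subset\partial F_0$. Then $g|_{\partial D}$ is essential in some $\partial T_i$ and null-homotopic in $T_i$, so it is a nonzero multiple of the meridian. Therefore $\int_Dg^*\omega$ is a nonzero integer. By (iii), there are at most $\Lambda$ such discs.

Let $F'$ be a component of $F$ that meets $\partial F_0$ and contains $q$ of these discs. All other components of $F'\cap F_1$, and all components of $F'\cap F_0$, have nonpositive Euler characteristic. Hence
\[
\chi_-(F'\cap F_0)=-\chi(F')+\chi(F'\cap F_1)\le\chi_-(F')+q.
\]
Every other component of $F$ lies entirely in $F_0$ or entirely in $F_1$. Summing, we get $\chi_-(F_0)\le\chi_-(F)+\Lambda$. Now apply Theorem \ref{t:gabai} to $g|_{F_0}$.
\end{proof}

\begin{remark}\label{r:open}
Theorems \ref{t:uniform} and \ref{t:main} extend to open solid tori with arbitrary boundary. An open set $U\subset\R^3$ homeomorphic to $\R^2\times\Sp^1$ is diffeomorphic to it. So $U$ is exhausted by smooth compact solid tori $T^j$ with a common core, and it suffices to check that $m(T^j)\to m(U)$.

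The moduli $m(T^j)$ increase and are at most $m(U)$. If their limit $m_\infty$ is finite, the differentials of almost minimizing maps, extended by zero, subconverge weakly in $L^3(U)$. The limit has the form $d\varphi_0+du$, where $\varphi_0$ has degree one on $U$ and $u\in W^{1,3}_{\mathrm{loc}}(U)$, and the cube of its norm is at most $m_\infty$. Smoothing $u$ by the Meyers--Serrin construction gives $m(U)\le m_\infty$.
\end{remark}

\section{Proof of the main theorem}\label{s:main}

The first two subsections do not involve the link. In them, $\sigma\ge0$ is a continuous, compactly supported function on $\R^3$ that is not identically zero. We write $\sigma(E)=\int_E\sigma\,dx$ and $Q(x,r)=x+[-r,r]^3$, and we define
\begin{equation}\label{eq:h}
h(x)=\sup_{r>0}\Big(\frac{\sigma(Q(x,r))}{r^3}\Big)^{1/2}.
\end{equation}
The function $h$ is positive. It is continuous because $\sigma$ is uniformly continuous. By the Hardy--Littlewood maximal theorem in $L^{3/2}$,
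\begin{equation}\label{eq:max}
\int_{\R^3}h^3\,dx\le C\int_{\R^3}\sigma^{3/2}\,dx.
\end{equation}

Let $G$ be a finite graph with a map to $\R^3$ that is affine on each edge. For a closed edge path $p$ in $G$, let $|p|$ be its number of edges, counted with multiplicity. A \emph{collar} from a closed polygon $\gamma$ to a path $p$ with $|p|>0$ is a piecewise affine map of an annulus to $\R^3$ that is a homotopy from $\gamma$ to the image of $p$. If $p$ is constant, a collar is a piecewise affine map of a disc with boundary $\gamma$.

\begin{prop}[Deformation into a graph]\label{p:deform}
Let $\gamma_1,\dots,\gamma_k$ be closed polygons in $\R^3$ and let $w_1,\dots,w_k>0$. There are a graph $G$ as above, closed edge paths $p_i$ in $G$, and collars $f_i$ from $\gamma_i$ to $p_i$ such that
\begin{enumerate}
\item[(a)] $G$ has at most $C\int\sigma^{3/2}\,dx$ edges;
\item[(b)] $\displaystyle\sum_iw_i\big(|p_i|+A_\sigma(f_i)\big)\le C\sum_iw_i\int_{\gamma_i}h\,ds$.
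\end{enumerate}
\end{prop}

We prove (a) in Section \ref{ss:graph} and (b) in Section \ref{ss:deform}.

\subsection{Construction of the graph}\label{ss:graph}
After a translation, all the polygons lie in $(0,R)^3$ for some $R>0$. Let $u\in[0,R)^3$ be a parameter, to be chosen in Section \ref{ss:deform}. The cube $Q_0=u+[-R,R)^3$ contains the polygons. By \emph{dyadic cubes} we mean $Q_0$ and the half-open cubes obtained from it by repeated bisection. We write $\ell(Q)$ for the side length of $Q$, and $3Q$ for the concentric cube of side $3\ell(Q)$.

Let $\mathcal S=\{2^{-j}R:j\ge0\}$. For $s\in\mathcal S$, the faces of the dyadic cubes of side $s$ lie in
\[
\Pi_s=\{x\in\R^3:\ x_n\in u_n+s\Z\text{ for some }n\in\{1,2,3\}\}.
\]
We only consider $u$ for which no vertex of a polygon lies in any $\Pi_s$. This excludes a null set, and it ensures that each polygon meets each $\Pi_s$ finitely many times.

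Call a dyadic cube $Q$ \emph{heavy} if $\sigma(3Q)>\ell(Q)$. If $x\in\overline Q$, then $3Q\subset Q(x,2\ell(Q))$. Consequently,
\begin{equation}\label{eq:heavy}
\ell(Q)\,h(x)\ge\tfrac13\qquad\text{if $Q$ is heavy and }x\in\overline Q.
\end{equation}
Summing a geometric series, we find that the number $N$ of heavy cubes satisfies
\begin{equation}\label{eq:count}
N=\int_{\R^3}\sum_{Q\ni x,\ Q\text{ heavy}}\ell(Q)^{-3}\,dx\le C\int_{\R^3}h^3\,dx\le C\int_{\R^3}\sigma^{3/2}\,dx.
\end{equation}

Call $Q_0$ and the children of heavy cubes \emph{marked}. For $x\in Q_0$, let $P(x)$ be the smallest marked cube containing $x$. No dyadic cube $Q$ with $x\in Q\subset P(x)$ is heavy, since otherwise its child containing $x$ would be a smaller marked cube. For such $Q$ we have $Q(x,\ell(Q))\subset\overline{3Q}$, and so $\sigma(Q(x,\ell(Q)))\le\ell(Q)$.

There are finitely many marked cubes. Each $\gamma_i$ therefore splits into finitely many closed arcs, on each of which $P(\cdot)$ is constant apart from finitely many points. We call this constant value the \emph{label} of the arc, and we merge consecutive arcs with equal labels. By continuity, every point $x$ of an arc with label $P$ satisfies
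\begin{equation}\label{eq:light}
x\in\overline P\qquad\text{and}\qquad\sigma(Q(x,s))\le s\quad\text{for }s=2^{-j}\ell(P),\ j\ge0.
\end{equation}

A \emph{transition} is a passage from one arc to the next. Consider a transition at a point $x$, and name the two labels $P\ne P'$ so that $\ell(P)\le\ell(P')$. Then $P\ne Q_0$, so the parent of $P$ is heavy. Moreover $x\in\partial P$. Indeed, if $x$ were interior to $P$, then $P(y)\subset P$ for all $y$ near $x$, which would force $P'=P$. Together with \eqref{eq:heavy}, this gives
\begin{equation}\label{eq:transition}
x\in\Pi_{\ell(P)}\qquad\text{and}\qquad\ell(P)\,h(x)\ge\tfrac16.
\end{equation}

Let $G$ be the graph whose vertices are the marked cubes, with one edge joining $P$ and $P'$ if these are the labels at some transition. The successive labels along $\gamma_i$ form a closed edge path $p_i$, and $|p_i|$ is the number of transitions on $\gamma_i$.

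To count the edges, let $x$, $P$, $P'$ be as above. Choose $y$ very close to $x$ with $P(y)=P'$, and let $Q$ be the dyadic cube of side $\ell(P)$ containing $y$. Then $Q$ is one of the at most $26$ neighbors of $P$. We have $Q\subset P'$, and $P'$ is the smallest marked cube containing $Q$. Thus $Q$ determines $P'$. There are at most $8N$ choices for $P$, so $G$ has at most $26\cdot8N$ edges. By \eqref{eq:count}, statement (a) holds for every admissible $u$.

\subsection{Proof of the deformation estimate}\label{ss:deform}
We first choose $u$. For $s\in\mathcal S$ put
\[
\psi_s(x)=\begin{cases}(s\,h(x))^{1/2}&\text{if }s\,h(x)\ge\frac16,\\0&\text{otherwise.}\end{cases}
\]
These functions do not depend on $u$, and summing a geometric series gives $\sum_{s\in\mathcal S}s^{-1}\psi_s\le Ch$.

If $u$ is uniformly distributed in $[0,R)^3$, then each of its coordinates is uniformly distributed modulo $s$. The mean value of $\sum_{x\in\gamma_i\cap\Pi_s}\psi_s(x)$, with points counted according to the parametrization of $\gamma_i$, is therefore at most $3s^{-1}$ times the arclength integral of $\psi_s$ over $\gamma_i$. Hence we can fix an admissible $u$ such that
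\begin{equation}\label{eq:shift}
\sum_iw_i\sum_{s\in\mathcal S}\ \sum_{x\in\gamma_i\cap\Pi_s}\psi_s(x)\le C\sum_iw_i\int_{\gamma_i}h\,ds.
\end{equation}

Next choose a point $z_P$ in each marked cube $P$, independently and uniformly at random. Map $G$ to $\R^3$ by sending the vertex $P$ to $z_P$. For each arc of $\gamma_i$ with label $P$, take the cone over the arc with apex $z_P$. For each transition, at a point $x$ and with labels $P$ and $P'$, take the triangle with vertices $x$, $z_P$, $z_{P'}$. Glued along the segments $[x,z_P]$ and $[x,z_{P'}]$, these pieces form a collar $f_i$ from $\gamma_i$ to $p_i$. If $\gamma_i$ has no transitions, the collar is a single cone.

Parametrizing the cone with apex $z$ over an arc $\beta$ by $(y,t)\mapsto(1-t)y+tz$, we see that its weighted area is at most
\begin{equation}\label{eq:cone}
\int_\beta\Big(\int_{[y,z]}\sigma\,ds\Big)\,ds(y).
\end{equation}
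We now estimate the expected weighted area of each piece.

\smallskip\noindent\emph{Cones over arcs.}
Let $x$ lie on an arc with label $P$. Apply Lemma \ref{l:average} with $K=Q(x,\ell(P))$, and then Lemma \ref{l:hedberg}, whose hypothesis is \eqref{eq:light}. This gives
\[
\mathbb E\int_{[x,z_P]}\sigma\,ds\le C\int_K\frac{\sigma(v)}{|x-v|^2}\,dv\le Ch(x).
\]
By \eqref{eq:cone}, the cones in $f_i$ have total expected weighted area at most $C\int_{\gamma_i}h\,ds$.

\smallskip\noindent\emph{Triangles.}
Consider a transition at $x$ with labels $P$ and $P'$, where $\ell=\ell(P)\le\ell(P')$. The cube $K=Q(x,\ell(P'))$ contains $\overline P$ and $\overline{P'}$. Put
\[
U(y)=\int_K\frac{\sigma(v)}{|y-v|^2}\,dv.
\]
The triangle is the cone with apex $z_{P'}$ over $[x,z_P]$. We use \eqref{eq:cone} and apply Lemma \ref{l:average} twice: first to $z_{P'}$ with the convex set $K$, and then to $z_P$ with the convex set $\overline P$. The expected weighted area of the triangle is thus at most
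\[
C\,\mathbb E\int_{[x,z_P]}U\,ds\le C\int_P\frac{U(y)}{|x-y|^2}\,dy\le C\ell^{1/2}\int_{\R^3}\frac{U(y)}{|x-y|^{5/2}}\,dy.
\]
For $v\ne x$, the integral $\int_{\R^3}|x-y|^{-5/2}|y-v|^{-2}\,dy$ converges, and by scaling it equals $C|x-v|^{-3/2}$. By Fubini's theorem the last expression in the display equals
\[
C\ell^{1/2}\int_K\frac{\sigma(v)}{|x-v|^{3/2}}\,dv.
\]
Lemma \ref{l:hedberg}, together with \eqref{eq:light} for the label $P'$, bounds this by $C(\ell\,h(x))^{1/2}$.

By \eqref{eq:transition}, we have $x\in\Pi_\ell$ and $(\ell\,h(x))^{1/2}=\psi_\ell(x)\ge6^{-1/2}$. So the transition contributes at most $1+C\psi_\ell(x)\le C\psi_\ell(x)$ to $|p_i|+\mathbb EA_\sigma(f_i)$.

\smallskip
Summing over all pieces and using \eqref{eq:shift}, we find that (b) holds in expectation. It therefore holds for some choice of the points $z_P$. This proves Proposition \ref{p:deform}.\qed

\subsection{An upper bound for the Thurston norm}\label{ss:upper}
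We return to the link $\T$ and write $\E=\E(\T)$.

\begin{prop}\label{p:upper}
There is an absolute constant $C_1\ge1$ with the following property. Suppose that all components of $\T$ are essential, and let $t\ge1$. Then there are a linear subspace $W\subset\Q^k$ and numbers $\kappa_1,\dots,\kappa_k\ge0$ such that
\[
\operatorname{codim}W\le C_1t^{-3/2}\E,\qquad\sum_i\kappa_i\le C_1t^{1/2}\E,
\]
and
\[
\Th a\le\sum_i\kappa_i|a_i|\qquad\text{for all }a\in W.
\]
\end{prop}

\begin{proof}
Choose $\omega_i$ on $T_i$ as in Lemma \ref{l:flux}, and put $\omega=\sum_i\omega_i$ and $\sigma=|\omega|/t$. The supports of the forms $\omega_i$ are disjoint, so
\[
\int\sigma^{3/2}\,dx\le2t^{-3/2}\E.
\]
Define $h$ by \eqref{eq:h}. Let $\gamma_i\subset\inte T_i$ be a closed polygon of degree $d_i\ge1$ given by Lemma \ref{l:curve}. By H\"older's inequality for sums, the disjointness of the tori, and \eqref{eq:max},
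\[
\sum_i\frac1{d_i}\int_{\gamma_i}h\,ds\le2\sum_im(T_i)^{-1/3}\|h\|_{L^3(T_i)}\le2\,\E^{2/3}\|h\|_{L^3(\R^3)}\le Ct^{-1/2}\E.
\]
Apply Proposition \ref{p:deform} with $w_i=1/d_i$. Let $[p_i]$ be the cellular $1$-chain of $G$ defined by $p_i$, and set
\[
W=\Big\{a\in\Q^k:\ \sum_i\frac{a_i}{d_i}[p_i]=0\Big\},\qquad
\kappa_i=\frac{|p_i|+tA_\sigma(f_i)}{d_i}.
\]
The subspace $W$ is defined by one equation for each edge of $G$. The required bounds on $\operatorname{codim}W$ and $\sum_i\kappa_i$ follow from (a) and (b), since $t\ge1$.

Let $a\in W$. By homogeneity we may assume that the numbers $b_i=a_i/d_i$ are integers. For each $i$ take $|b_i|$ copies of the collar $f_i$, oriented so that the boundary curve $\gamma_i$ has degree $\operatorname{sign}(b_i)\,d_i$. The remaining boundary circles of these copies have $\sum_i|b_i||p_i|$ sides in total, and each side runs along an edge of $G$.

Since $\sum_ib_i[p_i]=0$, each edge is traversed equally often in its two directions. Pair each side with one that traverses the same edge in the opposite direction, and glue paired sides according to their maps to $G$. The result is a compact oriented surface $F$ with a piecewise affine map $f:F\to\R^3$. Its boundary consists of the copies of the curves $\gamma_i$ and has total degree $b_id_i=a_i$ in $T_i$.

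If a component of $F$ is made from annuli with $q$ glued sides in total, its Euler characteristic is $v-q/2$, where $v\ge1$ is the number of vertices on those sides after gluing. All other components are discs. Therefore
\[
\chi_-(F)\le\sum_i|b_i||p_i|\qquad\text{and}\qquad A_{|\omega|}(f)=t\sum_i|b_i|A_\sigma(f_i).
\]
Lemma \ref{l:surface} now gives $\Th a\le\sum_i|b_i|d_i\kappa_i=\sum_i\kappa_i|a_i|$.
\end{proof}

\subsection{A lower bound for the Thurston norm}\label{ss:lower}

\begin{prop}\label{p:lower}
Suppose that all components of $\T$ are essential, and that the components $T_i$, $i\in I$, are pairwise nonparallel. Let $a\in\Q^k$ vanish outside $I$ and satisfy
\begin{equation}\label{eq:lk}
\sum_i\lk_{ij}a_i=0\qquad\text{for }j=1,\dots,k.
\end{equation}
Then $\Th a\ge\frac13\sum_i|a_i|$.
\end{prop}

\begin{proof}
We may assume that $a\in\Z^k$. Let $\lambda_j$ and $\mu_j$ be an oriented longitude and meridian of $T_j$. The boundary of $a$ in $H_1(\partial Y)$ has the form $\sum_j(a_j\lambda_j+b_j\mu_j)$, and it vanishes in $H_1(Y)$. The meridians form a basis of $H_1(Y)$, in which $\lambda_i=\sum_j\lk_{ij}\mu_j$. So \eqref{eq:lk} gives $b_j=0$ for all $j$.

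Among the properly embedded oriented surfaces $\Sigma$ representing $a$ with $\chi_-(\Sigma)=\Th a$, choose one with the fewest boundary circles. No boundary circle bounds a disc in $\partial Y$, since an innermost such circle could be capped off without increasing $\chi_-$. As all $T_i$ are essential, it follows that no component of $\Sigma$ is a disc.

The circles of $\partial\Sigma$ on a given torus $\partial T_j$ are parallel curves. If they were not coherently oriented, two adjacent ones would have opposite orientations. We could then attach the annulus between them and push it into $Y$. This preserves $\chi_-$, because the components involved have $\chi\le0$, and it reduces the number of boundary circles. Hence $\partial\Sigma\cap\partial T_j$ consists of exactly $|a_j|$ coherently oriented longitudes.

No component of $\Sigma$ is an annulus. An annulus joining two different tori would show that two components indexed by $I$ are parallel. An annulus with two coherently oriented boundary circles on the same torus, together with an annulus between them in that torus, would form an embedded Klein bottle in $\Sp^3$.

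A component of genus $g$ with $b\ge1$ boundary circles therefore has $g\ge1$ or $b\ge3$. In either case $-\chi=2g-2+b\ge b/3$. Summing over the components proves the claim.
\end{proof}

\subsection{The dimension count}\label{ss:end}

\begin{proof}[Proof of Theorem \ref{t:main}]
An inessential component lies in a ball disjoint from the other components. Deleting it decreases $\E$. It does not decrease $\nu$, because a disc or annulus in the new exterior can be isotoped off that ball. We may thus assume that all components are essential.

Let $I$ index a family of $\nu(\T)$ pairwise nonparallel components. Take $W$ and $\kappa_i$ from Proposition \ref{p:upper} with $t=1$, and take $m_0$ from Lemma \ref{l:linking}. Put
\[
S=\{i:\ m(T_i)<m_0\},\qquad S'=\{i:\ \kappa_i\ge\tfrac13\},\qquad J=I\setminus(S\cup S').
\]
Then $|S|\le m_0^{1/2}\E$ and $|S'|\le3C_1\E$. Let $W'$ be the space of all $a\in W$ that vanish outside $J$ and satisfy $\sum_i\lk_{ij}a_i=0$ for every $j\in S$. Counting equations gives
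\begin{equation}\label{eq:dim}
\dim W'\ge|J|-\operatorname{codim}W-|S|\ge\nu(\T)-\big(2m_0^{1/2}+4C_1\big)\E.
\end{equation}

If $i\in J$ and $j\notin S$, then $\lk_{ij}=0$ by Lemma \ref{l:linking}. So every $a\in W'$ satisfies \eqref{eq:lk} for all $j$. For a nonzero $a\in W'$, Propositions \ref{p:lower} and \ref{p:upper} would give
\[
\frac13\sum_{i\in J}|a_i|\le\Th a\le\sum_{i\in J}\kappa_i|a_i|<\frac13\sum_{i\in J}|a_i|.
\]
Hence $W'=0$, and \eqref{eq:dim} yields $\nu(\T)\le(2m_0^{1/2}+4C_1)\E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:widths}]
Apply Proposition \ref{p:upper} with $t=(2C_1\E/n)^{2/3}\ge1$. Then $\operatorname{codim}W\le n/2$, and every $a\in W$ satisfies
\[
\Th a\le C_1t^{1/2}\E\max_i|a_i|\le Cn^{-1/3}\E^{4/3}\max_i|a_i|.
\]
By continuity, the same bound holds on the real span of $W$.
\end{proof}

\appendix

\section{Two integral estimates}\label{appendix}

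The first estimate concerns the integral of a function along a random segment.

\begin{lemma}\label{l:average}
Let $P$ be a cube of side $\ell$, and let $K\supset P$ be a compact convex set of diameter at most $4\ell$. Let $y\in K$, and let $z$ be uniformly distributed in $P$. Then every Borel function $g\ge0$ satisfies
\[
\mathbb E\int_{[y,z]}g\,ds\le\frac{64}3\int_K\frac{g(v)}{|y-v|^2}\,dv.
\]
\end{lemma}

\begin{proof}
Write $K=\{y+r\theta:\ \theta\in\Sp^2,\ 0\le r\le r(\theta)\}$, where $r(\theta)\le4\ell$. The expectation is at most
\[
\ell^{-3}\int_{\Sp^2}\int_0^{r(\theta)}r^2\int_0^rg(y+s\theta)\,ds\,dr\,d\theta
\le\frac{64}3\int_{\Sp^2}\int_0^{r(\theta)}g(y+s\theta)\,ds\,d\theta.
\]
The last double integral equals $\int_Kg(v)|y-v|^{-2}\,dv$.
\end{proof}

The second is a variant of Hedberg's inequality \cite{He}.

\begin{lemma}\label{l:hedberg}
Let $\sigma$ and $h$ be as in \eqref{eq:h}. Suppose that $\sigma(Q(x,s))\le s$ for all $s=2^{-j}\ell$, $j\ge0$. Then, for $\alpha\in\{\frac32,2\}$,
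\[
\int_{Q(x,\ell)}\frac{\sigma(v)}{|x-v|^\alpha}\,dv\le C\,h(x)^{\alpha-1}.
\]
\end{lemma}

\begin{proof}
On $Q(x,s)\setminus Q(x,s/2)$ we have $|x-v|\ge s/2$. Moreover $\sigma(Q(x,s))\le\min\{s,\,s^3h(x)^2\}$. With $s$ ranging over the numbers $2^{-j}\ell$, the integral is therefore at most
\[
2^\alpha\sum_{s\le1/h(x)}s^{3-\alpha}h(x)^2+2^\alpha\sum_{s>1/h(x)}s^{1-\alpha}.
\]
Since $1<\alpha<3$, both geometric sums are bounded by $Ch(x)^{\alpha-1}$.
\end{proof}

\end{document}
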